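\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Cc}{\mathcal C}
\newcommand{\rr}{\mathsf r}
\newcommand{\ww}{\mathsf w}
\newcommand{\sur}{\mathsf s}
\newcommand{\tO}{\widetilde O}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title[Gumbel laws on percolation clusters]{Gumbel fluctuations for the cover time and the free field of supercritical percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider supercritical bond percolation in dimension $d\ge3$. We prove that the cover time of the largest cluster of the torus of side $N$ has Gumbel fluctuations, on the scale $N^d\log N$. The maximum of the Gaussian free field on the infinite cluster has Gumbel fluctuations too, of order one. Both results hold for every $p\in(p_c,1)$ and almost every environment.

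The extreme values come from rare places where the environment has a large resistance. We first determine the exponential tail of the resistance to infinity. We then show that the extreme values are shared among many nearly independent traps of a common depth.
\end{abstract}
\maketitle

\section{Introduction}

Bond percolation on $\ZZ^d$ declares each edge open with probability $p$, independently of the others. Throughout, $d\ge3$ and $p_c<p<1$. The configuration $\omega$ is called the environment, and $\Cc_\infty$ is its unique infinite cluster. We also consider percolation on the torus $\TT_N=(\ZZ/N\ZZ)^d$. Its largest cluster is $\Cc_N$, and $m_N$ is the number of edges of $\Cc_N$.

We study two extreme values. The first is the cover time $T_N$: the number of steps that the simple random walk on $\Cc_N$, started from its stationary law, needs to visit every vertex. The second is
$$M_N=\max\{\varphi_x: x\in\Cc_\infty\cap\{1,\dots,N\}^d\}.$$
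Here $\varphi$ is the free field, that is, the centered Gaussian field whose covariance $G$ is the Green function of the Laplacian of $\Cc_\infty$ with unit conductances.

Without disorder, both limit laws are known. Belius \cite{Bel} proved that the cover time of the full torus, which is of order $N^d\log N$, has Gumbel fluctuations. Chiarini, Cipriani and Hazra \cite{CCH} did the same for the maximum of the free field on $\ZZ^d$. Benjamini and Mossel \cite{BM} asked how percolation affects the cover time and announced a change in its order. Abe \cite{Abe} proved that the largest cluster of a box has maximal resistance of order $\log N$ and cover time of order $N^d\log^2N$. To our knowledge these are the sharpest published estimates, and no limit law was known for $T_N$ or $M_N$. We obtain both limit laws in the whole supercritical phase.

\subsection{Resistance and rare environments.}
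Let $R(x)=G(x,x)$ be the effective resistance between $x\in\Cc_\infty$ and infinity. Given $\omega$, the variable $\varphi_x$ is Gaussian with variance $R(x)$. Likewise, the walk misses $x$ during $2m_Nv$ steps with probability close to $e^{-v/R(x)}$. The mean number of vertices with $\varphi_x>\sqrt{2v}$ and the mean number of unvisited vertices are thus both governed by
\begin{equation}\label{first}
N^d\,\EE\big[e^{-v/R(0)};\,0\in\Cc_\infty\big].
\end{equation}
The resistance is unbounded, since the cluster contains long dead ends.

Our approach comes from the work of Bansaye and Bitseki Penda \cite{BB} on bifurcating autoregressive processes. There the value of an individual is Gaussian given its line of descent, with a random variance. In their weakly stable regime, large values are caused by a large deviation of this variance. They first estimate this deviation by Kesten's theorem. They then restrict the population to the individuals with a large variance, and show that correlations inside this subpopulation are negligible. We follow these steps, with the cluster in place of the line of descent. The substitute for Kesten's theorem has to be proved, and the second step has to be made precise up to a factor $1+o(1)$.

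\subsection{Large deviations and limit laws: main results.}
Theorem \ref{thm:tail} provides a constant $\kappa=\kappa(d,p)\in(0,\infty)$ such that
$$\PP(0\in\Cc_\infty,\ R(0)\ge t)=e^{-\kappa t+o(t)}.$$
Write $P_\omega$ for probabilities given the environment. For almost every environment and all real $s$, we obtain the following limits.
\begin{itemize}
\item[$i)$] (Theorem \ref{thm:max}.) For a deterministic sequence $b_N\sim d\log N/\sqrt{2\kappa}$,
$$P_\omega\Big(M_N\le b_N+\frac{s}{\sqrt{2\kappa}}\Big)\longrightarrow e^{-e^{-s}}.$$
\item[$ii)$] (Theorem \ref{thm:cover}.) For a deterministic sequence $u_N\sim(d\log N)^2/(4\kappa)$,
$$P_\omega\Big(\frac{T_N}{2m_N}\le u_N+s\,\frac{d\log N}{2\kappa}\Big)\longrightarrow e^{-e^{-s}}.$$
\end{itemize}
When \eqref{first} is of order one, its main contribution comes from resistances close to
$$t_N=\frac{d\log N}{2\kappa}.$$
There are $N^{d/2+o(1)}$ traps of this depth, and each produces an extreme value with probability $N^{-d/2+o(1)}$. The deepest traps are twice as deep, but they are too few to matter.

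The logarithmic tail of $R(0)$ is enough for the limit laws. Its subexponential corrections only move $b_N$ and $u_N$. We define these sequences as quantiles of local variables, and we do not expand them beyond the first order.

\subsection{Extreme values in related models.}
In dimension two, Schweiger and Zeitouni \cite{SZ} obtained the limit law of the maximum for $p$ close to $1$, under a condition which makes vertices of large variance negligible. In our setting these vertices are always the relevant ones. We do not treat $d=2$.

Cover times are tied to free fields by the results of Ding, Lee and Peres \cite{DLP} and Zhai \cite{Zhai}. Here the error term in \cite{Zhai} is of order $N^d(\log N)^{3/2}$, which exceeds the fluctuations, so $ii)$ needs its own proof. As in \cite{Bel}, we compare the walk with a Poisson cloud of paths, in the spirit of \cite{Szn}.

The existence of $\kappa$ meets an obstacle known for self-attracting walks \cite{HH}. Two parts of a trap may share closed edges, and the end of a trap may be buried inside it. Traps therefore cannot simply be cut or concatenated. We turn them into closed rings, which can be joined like self-avoiding polygons \cite{MS}.

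\subsection{Notation and standard estimates.}
Distances are taken in the supremum norm and $Q(x,n)=x+[-n,n]^d$. The constants $c,C>0$ depend on $d$ and $p$ unless otherwise stated. For a finite set $B$, the Green function killed outside $B$ is $G_B$. For electrical networks we refer to \cite{LP}. We use the following results.
\begin{itemize}
\item[(P1)] The cluster of $0$ is finite and reaches distance $n$ with probability at most $Ce^{-cn}$ \cite[Section 8.4]{Gri}. A boundary vertex of a half-space is connected to infinity inside it with probability $\theta_+>0$ \cite{GM}.
\item[(P2)] The probability that $0$ is connected to distance $n$, but not by an open path of at most $Cn$ edges, is at most $Ce^{-cn}$ \cite[Theorem 1.1]{AP}.
\item[(P3)] Call $x$ \emph{$\ell$-good} if the open subgraph of $Q(x,10\ell)$ has exactly one component of diameter at least $\ell/2$, and this component meets every subcube of side $\ell$. This fails with probability at most $Ce^{-c\ell}$ \cite{Pis,PP}.
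\item[(P4)] There are $\zeta\in(0,1]$ and variables $S(x)$ with $\PP(S(x)\ge n)\le Ce^{-cn^\zeta}$ such that $G(x,y)\le C|x-y|^{2-d}$ for $x,y\in\Cc_\infty$ with $|x-y|\ge S(x)$ \cite[Theorem 2]{DG}.
\end{itemize}
By (P4) and the Markov property,
\begin{equation}\label{local}
0\le R(x)-G_B(x,x)\le C/n\qquad\text{if } B\supset Q(x,n)\text{ and } n\ge S(x).
\end{equation}

\section{Large deviations of the resistance}

\begin{theorem}\label{thm:tail}
There is $\kappa\in(0,\infty)$ such that
$$\lim_{t\to\infty}\frac1t\log\PP(0\in\Cc_\infty,\ R(0)\ge t)=-\kappa.$$
\end{theorem}

Let $\kappa_-$ and $\kappa_+$ be the lower and upper limits of $-t^{-1}\log\PP(0\in\Cc_\infty,R(0)\ge t)$. A straight dead end attached to an infinite path in a half-space shows that $\kappa_+<\infty$. We shall prove that $\kappa_->0$, and that $\kappa_-\ge\lambda$ whenever $0<\lambda<\kappa_+$. Such a $\lambda$ is fixed in Lemmas \ref{lem:neck}--\ref{lem:tile}.

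The argument goes as follows. Closed rings can be joined into traps of any depth, so $\lambda<\kappa_+$ bounds their generating function. By reflection, this bounds the generating function of the strands which cross a cube. Finally, an arbitrary trap is cut into such strands.

\subsection{Closed rings}
Let $k\ge2$. The cubes $kz+\{0,\dots,k-1\}^d$, $z\in\ZZ^d$, are called \emph{cells}. A \emph{bead} is a connected subgraph of $\ZZ^d$ contained in a cell, and a \emph{link} is an edge between two cells. A \emph{closed wiring} $W$ is a finite collection of vertex-disjoint beads and of links, in which each link joins two beads and each bead meets exactly two links. Its components are cyclic chains, which we call \emph{rings}.

The resistance of a bead is its effective resistance between the points where its two links are attached. We write
\begin{itemize}
\item $\rr(W)$ for the sum of the resistances of the beads;
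\item $\sur(W)$ for the number of vertices of beads which have a neighbor in another cell;
\item $\ww(W)$ for the probability that every bead is a component of the open subgraph of its cell.
\end{itemize}
For a finite graph $H\subset\ZZ^d$, let $[H]$ be the probability that its edges are open and all other edges touching it are closed.

To make room for surgery, we \emph{inflate} the lattice. Each cell is placed at the center of a \emph{block} of side $k+8$, and each link becomes a straight path of nine edges. This turns $W$ into a graph $\widehat W$. There are at most $\sur(W)$ links, so
\begin{equation}\label{inflate}
[\widehat W]\ge\ww(W)a^{\sur(W)},\qquad a=\min(p,1-p)^{18d}.
\end{equation}

For a rectangular box $Q$, let $S_j(Q)$ be the shell of vertices at distance $j$ from $Q$. A block consists of a cell and its shells $S_1,\dots,S_4$. Suppose that two consecutive shells of a box are met only by links perpendicular to its faces, and that these links belong to at least two rings. Lemma \ref{lem:switch} in the Appendix gives two links of different rings and, in each shell, a path which joins them and avoids the other links. A \emph{switch} adds these two paths and deletes, on both links, the edge between the shells. It merges two rings into one, again a cyclic chain of beads and simple paths.

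A \emph{necklace} is a ring obtained from an inflated closed wiring by switches in the shells $S_1,S_2$ of distinct cells. It occupies at least two blocks. In each of them it meets $S_3\cup S_4$ along links only, and along at least one. Its first and last blocks refer to the lexicographic order. Its \emph{width} is the number of layers of blocks orthogonal to $e_1$ that it meets.

\begin{lemma}\label{lem:neck}
For all $k\ge2$, the sum of $[H]e^{\lambda\rr(H)}$ over the necklaces with a given first block and a given width is at most $e^{Ck^d}$.
\end{lemma}

\begin{proof}
Suppose that a finite family $\mathcal F$ of such necklaces has sum $Z\ge e^{C_1k^d}$, with $C_1$ large. Let $\mu$ be the mean of $\rr$ under the probability $Z^{-1}[H]e^{\lambda\rr(H)}$ on $\mathcal F$. Since $\sum_{\mathcal F}[H]\le(k+8)^d$, we have $\mu>0$.

Take $H_1,\dots,H_n\in\mathcal F$. Translate $H_{i+1}$ so that its first block follows the last block of $H_i$ in the direction $e_1$. The necklaces then lie in disjoint layers. Let $Q_i$ be the smallest box containing the two cells of the $i$-th junction. The shells $S_3(Q_i),S_4(Q_i)$ lie in the two corresponding blocks, and they are met only by links of $H_i$ and $H_{i+1}$. One switch at each junction produces a single ring.

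We open this ring in the first block of $H_1$, which has not been modified. Fix a vertex $y\in S_4$ facing the cell in the direction $-e_1$. No link goes in that direction. Add the edge $\{y,y+e_1\}$ and a shortest path in $S_3$ from $y+e_1$ to the set of links. On the link reached, delete the edge between $S_3$ and $S_4$, and call $x$ its end in $S_4$. In the resulting graph $H$, the resistance between $x$ and $y$ is at least $\sum_i\rr(H_i)$, by the series law.

Let $\mathcal E(H)$ be the following event. The edges of $H$ and the edge $\{y,y-e_1\}$ are open, all other edges touching $H$ are closed, and $y-e_1$ is connected to infinity in $\{z:z_1<y_1\}$. On this event $x\in\Cc_\infty$ and $R(x)\ge\sum_i\rr(H_i)$. The events $\mathcal E(H)$ are disjoint for distinct $H$.

At most $2n$ blocks were modified, so $\PP(\mathcal E(H))\ge\theta_+e^{-Cnk^d}\prod_i[H_i]$. Since the width is given, $H$ determines the modified blocks. Hence it arises from at most $e^{Cnk^d}$ sequences. Take $C_1\ge2C$ and $n=\lceil t/\mu+t^{2/3}\rceil$. By Chebyshev's inequality under the tilted law, $t\le\sum_i\rr(H_i)\le t+o(t)$ with probability tending to one. Therefore
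$$(k+8)^d\,\PP(0\in\Cc_\infty,R(0)\ge t)\ge\theta_+\big(Ze^{-2Ck^d}\big)^ne^{-\lambda t-o(t)}\ge e^{-\lambda t-o(t)}.$$
This contradicts $\lambda<\kappa_+$.
\end{proof}

Distinct rings may share closed edges, so their weights do not factorize. We merge the rings which do.

\begin{lemma}\label{lem:closed}
Let $n\ge k\ge2$ and $M\ge1$. Summing over the closed wirings which lie in a given cube of side $n$ and have at most $M$ rings,
$$\sum_W\ww(W)a^{\sur(W)}e^{\lambda\rr(W)}\le\exp\big(CM(k^d+\log n)\big).$$
\end{lemma}

\begin{proof}
Inflate $W$ and examine the blocks in turn. If a block meets at least two of the current rings, perform one switch in its shells $S_1,S_2$. There are fewer than $M$ switches. We end with necklaces $H_1,\dots,H_j$, where $j\le M$ and $\sum_i\rr(H_i)=\rr(W)$.

A block without a switch meets at most one necklace. Vertices of different blocks are adjacent only along links. Thus every lattice edge between two necklaces lies in a block with a switch. With \eqref{inflate}, this gives
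$$\ww(W)a^{\sur(W)}\le[\widehat W]\le e^{CMk^d}\prod_i[H_i].$$
The wiring is recovered from the necklaces, the list of modified blocks and their former contents. This leaves at most $\exp(CM(k^d+\log n))$ possibilities. Each necklace has at most $n^{d+1}$ choices of first block and width, and Lemma \ref{lem:neck} concludes.
\end{proof}

\subsection{Strands in a cube}
Let $K$ be a multiple of $k$, and group the cells into cubes of side $K$, called \emph{tiles}. An \emph{arc} is a chain of beads and links in a tile whose first and last links leave the tile. These two links are its \emph{exits}. A \emph{content} of the tile is a family of vertex-disjoint arcs. The quantities $\rr,\sur,\ww$ are defined as before. For a nonempty set $E$ of edges leaving the tile, put
$$Z_E=\sum_{W\text{ content with set of exits }E}\ww(W)a^{\sur(W)}e^{\lambda\rr(W)}.$$

\begin{lemma}\label{lem:tile}
We have $Z_E\le\exp\big(C|E|(k^d+\log K)\big)$.
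\end{lemma}

\begin{proof}
Consider a cube made of $n^d$ tiles, with $n=2K$. Assign $E$ to one tile, and extend this assignment by reflections in the hyperplanes between adjacent tiles. Give each tile an arbitrary content with the assigned exits. Exits match between adjacent tiles, and the total weight of these choices is $Z_E^{n^d}$.

It remains to close the exits on the boundary of the large cube. For a face orthogonal to $e_i$, choose $j\ne i$ and group the layers of tiles orthogonal to $e_j$ into consecutive pairs. In each pair, the exits on this face are symmetric about the middle hyperplane. Take two symmetric exits at distance $h-\frac12$ from that hyperplane. Extend both to distance $h$ from the cube, and join them by a segment parallel to $e_j$.

These paths are nested, hence disjoint. They have at most $CKn^{d-1}|E|\le Cn^d|E|$ vertices in total. The cells cut them into beads and links, which contribute a factor at least $e^{-Cn^d|E|}$ to the weight.

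We have built distinct closed wirings in a cube of side at most $CK^2$. Every ring contains an exit, so there are at most $n^d|E|$ rings. By Lemma \ref{lem:closed},
$$Z_E^{n^d}e^{-Cn^d|E|}\le\exp\big(Cn^d|E|(k^d+\log K)\big).\qedhere$$
\end{proof}

\subsection{The shape of a trap}
In this subsection $\tO(\cdot)$ hides a deterministic power of $\log t$. We use the following observation. If $\omega^F$ is obtained by closing a fixed set $F$ of edges, then $\PP(\omega^F\in\mathcal E)\le(1-p)^{-|F|}\PP(\mathcal E)$. For fixed $\eta>0$, a union bound gives
\begin{equation}\label{close}
\PP\big(\omega^F\in\mathcal E\text{ for some }F\text{ with }|F|\le t^{1-\eta}\big)\le e^{o(t)}\PP(\mathcal E),
\end{equation}
provided $F$ is restricted to a box of size polynomial in $t$.

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Let $D=Q(0,t^{2/\zeta})$ and $\ell=\lceil\log^2t\rceil$. Divide $\ZZ^d$ into cubes of side $\ell$, and call a cube bad if its lowest corner is not $\ell$-good. Let $\mathcal B$ be the union of the bad cubes meeting $D$. By (P3) and finite range dependence, there are more than $t$ of them with probability at most $(C|D|e^{-c\ell})^{ct}$. Using also (P4), we may discard an event of superexponentially small probability and assume that
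$$0\in\Cc_\infty,\qquad R(0)\ge t,\qquad|\mathcal B|\le t\ell^d,\qquad G(0,\cdot)\le1\text{ outside }D.$$

\emph{Step 1: the voltage slabs are small.}
For $V\subset\Cc_\infty\cap D$, let $\partial V$ be the set of open edges leaving $V$. At least $|V|/\ell^d$ cubes meet $V$. By the isoperimetric inequality of $\ZZ^d$, at least $c(|V|/\ell^d)^{2/3}$ of them have a neighbor which does not meet $V$. If such a cube is good, its large component contains both a vertex of $V$ and a vertex of that neighbor. An edge of $\partial V$ then lies within distance $10\ell$. Hence
\begin{equation}\label{iso}
|V|^{2/3}\le C\ell^d\big(|V\cap\mathcal B|+|\partial V|\big).
\end{equation}

Put $f=R(0)-G(0,\cdot)$ on $\Cc_\infty$, so that $\{f<t-1\}\subset D$. For $0<s<R(0)$, the cut $\Pi(s)=\partial\{f<s\}$ carries a unit current:
$$\sum_{e\in\Pi(s)}|\nabla f(e)|=1.$$
In particular $|\nabla f|\le1$. Integrating in $s$ shows that the edges on which $f$ takes its values in an interval $I$ have total energy $\sum|\nabla f|^2\le|I|$.

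For $0\le j\le t/2-2$, let $n_j=|\{2j\le f<2j+2\}|$. Let $l_e$ be the length of the set of $s\in(2j,2j+2)$ such that $e\in\Pi(s)$. At most $2dn_j$ edges have $l_e>0$, and $\sum_el_e^2\le\sum_el_e|\nabla f(e)|=2$. By the Cauchy--Schwarz inequality, $\sum_el_e\le2\sqrt{dn_j}$. So there is $s_j\in(2j,2j+2)$ with
\begin{equation}\label{cut}
|\Pi(s_j)|\le\sqrt{dn_j}.
\end{equation}
Set $s_{-1}=n_{-1}=0$. Apply \eqref{iso} to $V_j=\{s_{j-1}\le f<s_{j+1}\}$, and use \eqref{cut} and Young's inequality:
$$n_j^{2/3}\le C\ell^d|V_j\cap\mathcal B|+C\ell^{4d}+\tfrac14\big(n_{j-1}^{2/3}+n_{j+1}^{2/3}\big).$$
A vertex belongs to at most two sets $V_j$. The sums $\Sigma_j=\sum_{i\le j}n_i^{2/3}$ therefore satisfy $\Sigma_j\le Ct\ell^{4d}+\Sigma_{j+1}/3$, and they are bounded by $|D|$. Iterating $\ell$ times from $J=\lfloor t/2\rfloor-\ell-2$ gives
\begin{equation}\label{sum}
\sum_{j\le J}n_j^{2/3}=\tO(t),\qquad s_J=t-O(\ell),\qquad|\Pi(s_J)|=\tO(t^{3/4}).
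\end{equation}

\emph{Step 2: $\kappa_->0$.}
Closing $\Pi(s_J)$ makes the cluster of $0$ finite. By \eqref{close} and (P1), this cluster reaches distance $\varepsilon t$ with probability at most $e^{-c\varepsilon t+o(t)}$. If it does not, every open path from $0$ to distance $\varepsilon t$ crosses $\Pi(s_J)$. Such a path has at least $s_J$ edges, since $|\nabla f|\le1$. For small $\varepsilon$, this has probability at most $Ce^{-c\varepsilon t}$ by (P2).

\emph{Step 3: a thin subgraph.}
Take $k=\lceil t^{1/(2d(d+1))}\rceil$ and $K=k^{d+1}$, so that $K^d=O(\sqrt t)$. For $0\le j\le J$, the layer $Y_j=\{s_{j-1}\le f<s_j\}$ has at most $z_j=n_{j-1}+n_j$ vertices. Call it \emph{large} if $z_j>k$, and \emph{small} otherwise. By \eqref{sum},
$$\sum_j\sqrt{z_j}=\tO(t),\qquad\sum_{\rm large}\sqrt{z_j}=\tO(tk^{-1/6}),\qquad\sum_{\rm small}z_j=\tO(tk^{1/3}).$$
Consider the random path which starts from $0$, moves to a neighbor with a larger value of $f$ with probability proportional to the increment, and stops when $f\ge s_J$. It uses an edge $e$ with probability at most $|\nabla f(e)|$. At most $2dz_j$ edges touch $Y_j$, and their energy is at most $6$. The path thus uses at most $C\sqrt{z_j}$ of them on average. By Markov's inequality, some realization $\xi$ has length $\tO(t)$ and has $\tO(tk^{-1/6})$ vertices in large layers.

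Let $\Gamma$ be the graph whose vertices are those of the small layers and those of $\xi$ in the large layers. Its edges are the open edges between vertices of small layers, and the edges of $\xi$ other than the last. It has $\tO(tk^{1/3})$ vertices.

Let $F$ be the set of open edges which touch $\Gamma$ without belonging to it. Such an edge touches $\xi$ in a large layer, or lies in one of the two cuts bounding a large layer, or lies in $\Pi(s_J)$. By \eqref{cut} and \eqref{sum}, $|F|\le t^{1-\eta}$ for some $\eta=\eta(d)>0$. In $\omega^F$, the graph $\Gamma$ is a union of clusters.

\emph{Step 4: cutting into arcs.}
Translate the grids of cells and tiles by a uniform vector of $\{0,\dots,K-1\}^d$. By Markov's inequality, there is a translation for which
\begin{itemize}
\item $\tO(tk^{-2/3})$ vertices of $\Gamma$ have a neighbor in another cell;
\item $\xi$ changes cell $\tO(t/k)$ times, and changes tile $\tO(t/K)$ times.
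\end{itemize}
Removing the edges between cells splits $\Gamma$ into beads. Let $H_1$ be the bead of $0$, and let $H_{i+1}$ be the bead entered by $\xi$ after its last visit to $H_i$. This gives a chain of distinct beads $H_1,\dots,H_q$, joined by links of $\xi$, with $q=\tO(t/k)$.

Let $r_i$ be the resistance of $H_i$ between its entry and exit points in this chain. Let $\Delta_i$ be the increment of $f$ between these points, and $\mathcal D_i$ the energy of $f$ in $H_i$. Dirichlet's principle gives $r_i\mathcal D_i\ge\Delta_i^2$, hence $r_i\ge2\Delta_i-\mathcal D_i$. Since $\sum_i\Delta_i\ge s_J-q$ and $\sum_i\mathcal D_i\le s_J$, we get
$$\sum_ir_i\ge s_J-2q=t-o(t).$$
Discard the beads which precede the first link of the chain between two tiles, and those which follow the last one. The resistance lost is at most $2K^d=o(t)$. What remains is a family $W$ of contents of tiles meeting $D$, with
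$$\rr(W)\ge t-o(t),\qquad\sur(W)=o(t),\qquad\tO(t/K)\text{ exits in total}.$$
In $\omega^F$, its beads are components of the open subgraphs of their cells.

By \eqref{close} and a union bound over the translations, the probability that such a family exists is at most
$$e^{o(t)}\sum_W\ww(W)\le e^{-\lambda t+o(t)}\sum_W\ww(W)a^{\sur(W)}e^{\lambda\rr(W)}.$$
There are $e^{\tO(t/K)}$ choices for the exits. Once they are fixed, the last sum is bounded by a product of factors $Z_E$. By Lemma \ref{lem:tile}, this product is at most $\exp(\tO(tk^d/K))=e^{o(t)}$. Thus $\kappa_-\ge\lambda$, and the proof is complete.
\end{proof}

\section{Limit laws for the extreme values}

\subsection{The contribution of the environment}
Let $w=\lfloor\exp((\log N)^{1/4})\rfloor$ and consider a grid of cubes of side $w^2$. Removing $w+1$ layers on each side of such a cube leaves its \emph{core} $A$. The \emph{window} $B$ of $A$ is the set of vertices within distance $\rho$ of $A$. We take $\rho=w$ for the field and $\rho=w^{20d}$ for the walk.

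Let $A^\circ$ be the set of vertices of $A$ connected to $B^c$. The \emph{depth} of the core is
$$\sigma_A=\max_{x\in A^\circ}G_B(x,x),$$
with $\sigma_A=0$ if $A^\circ$ is empty. By (P1), (P4) and \eqref{local}, $A^\circ=A\cap\Cc_\infty$ and $|\sigma_A-\max_{A^\circ}R|\le1$, outside an event of probability smaller than any power of $N$. Since $|A|=N^{o(1)}$, Theorem \ref{thm:tail} yields
\begin{equation}\label{depth}
\PP(\sigma_A\ge\tau\log N)=N^{-\kappa\tau+o(1)}\qquad(\tau>0).
\end{equation}

In both problems, the probability that $A$ produces a value above the level $v$ will be described by a continuous nonincreasing function $F_A(v)\in[0,1]$. It depends on the edges touching $B$, in a translation invariant way, and has the following properties.
\begin{itemize}
\item[(H1)] $F_A(v)\le|A|e^{-v/\sigma_A}$.
\item[(H2)] For each fixed $\Lambda>1$, uniformly when $\sigma_A/\log N$ and $v/\log^2N$ lie in $[1/\Lambda,\Lambda]$ and $|h|\le\Lambda\log N$,
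$$F_A(v)\ge N^{-o(1)}e^{-v/\sigma_A},\qquad F_A(v+h)=(1+o(1))\,e^{-h/\sigma_A}F_A(v).$$
\end{itemize}

\begin{prop}\label{prop:env}
Assume {\rm(H1)} and {\rm(H2)}. There are $c_0>0$ and a deterministic sequence $v_N\sim(d\log N)^2/(4\kappa)$ with the following property. For each $N$, take at most $2N^d$ deterministic families of cores in $Q(0,2N)$ or in $\TT_N$, each consisting of $(1+o(1))(N/w^2)^d$ cores of one grid. Then almost surely, for every real $s$ and uniformly over the families,
$$\sum_AF_A(v_N+st_N)\longrightarrow e^{-s},\qquad\max_AF_A(v_N+st_N)=O(N^{-c_0}).$$
\end{prop}

\begin{proof}
Let $v\sim\alpha\log^2N$ with $\alpha>0$. Split the range of $\sigma_A/\log N$ into short intervals. By \eqref{depth}, (H1) and (H2), the depths near $\tau\log N$ contribute to $\EE F_A(v)$ with the exponent $-\kappa\tau-\alpha/\tau$. This exponent has a unique maximum, at $\tau=\sqrt{\alpha/\kappa}$. Hence
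$$\EE F_A(v)=N^{-2\sqrt{\kappa\alpha}+o(1)}.$$
Moreover, for each $\varepsilon>0$, the event $|\sigma_A/\log N-\sqrt{\alpha/\kappa}|>\varepsilon$ contributes less by a power of $N$.

By continuity, we can choose $v_N$ such that $(N/w^2)^d\,\EE F_A(v_N)=1$. The corresponding value of $\alpha$ is $d^2/(4\kappa)$, and the dominant depth is $t_N$. The second part of (H2) then gives
$$(N/w^2)^d\,\EE F_A(v_N+st_N)\longrightarrow e^{-s}.$$

Let $\Lambda=(d+3)/\kappa$. By \eqref{depth} and the Borel--Cantelli lemma, almost surely all the cores considered have depth at most $\Lambda\log N$ when $N$ is large. By (H1), the truncated variables $F_A(v_N+st_N)\mathbf 1_{\{\sigma_A\le\Lambda\log N\}}$ are at most $N^{-c_0}$ for large $N$, with $c_0=d^2/(8\kappa\Lambda)$. Their sum over a family still has mean $e^{-s}+o(1)$.

Each family splits into $N^{o(1)}$ classes of independent variables. By Bernstein's inequality in each class, the sum deviates from its mean by a fixed amount with probability at most $\exp(-N^{c_0/2})$ for large $N$. We conclude by a union bound and the Borel--Cantelli lemma for rational $s$, and by monotonicity for all $s$.
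\end{proof}

\subsection{The maximum of the free field}

\begin{theorem}\label{thm:max}
There is a deterministic sequence $b_N\sim d\log N/\sqrt{2\kappa}$ such that, almost surely, for all real $s$,
$$\lim_{N\to\infty}P_\omega\big(\sqrt{2\kappa}\,(M_N-b_N)\le s\big)=e^{-e^{-s}}.$$
\end{theorem}

\begin{proof}
Let $\varphi^B$ be the centered Gaussian field with covariance $G_B$, and set
$$F_A(v)=P_\omega\Big(\max_{A^\circ}\varphi^B>\sqrt{2v}\Big).$$
Write $\sigma=\sigma_A$ and $u=\sqrt{2v}$. Let $\Phi$ be the standard normal distribution function and $\overline\Phi=1-\Phi$. Then
\begin{equation}\label{gauss}
\overline\Phi(u/\sqrt\sigma)\le F_A(v)\le|A|\,\overline\Phi(u/\sqrt\sigma).
\end{equation}
This proves (H1) and the first part of (H2).

By Ehrhard's inequality \cite{Ehr}, the function $g(u)=\Phi^{-1}(P_\omega(\max_{A^\circ}\varphi^B\le u))$ is concave. In the range of (H2), both $u$ and $\sigma$ are of order $\log N$, while $\log|A|=O((\log N)^{1/4})$. So \eqref{gauss} gives $g(u)=u/\sqrt\sigma+o(1)$. Comparing with the values at $u/2$ and $2u$, concavity forces the slopes of $g$ near $u$ to be $(1+o(1))/\sqrt\sigma$. For $u'=\sqrt{2(v+h)}=u+O(1)$, we deduce
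$$\frac{F_A(v+h)}{F_A(v)}=\frac{\overline\Phi(g(u'))}{\overline\Phi(g(u))}=(1+o(1))\,e^{-u(u'-u)/\sigma}=(1+o(1))\,e^{-h/\sigma}.$$
Thus Proposition \ref{prop:env} applies. Put $b_N=\sqrt{2v_N}$, so that
$$\sqrt{2(v_N+st_N)}=b_N+s/\sqrt{2\kappa}+o(1).$$

For each of the $w^{2d}$ translates of the grid, consider two families: the cores contained in $\{1,\dots,N\}^d$, and the cores which meet it. Almost surely, for large $N$, all these cores satisfy $A^\circ=A\cap\Cc_\infty$ and $S(x)\le w$ for $x\in A^\circ$.

The windows of a grid are disjoint and not adjacent. The Markov property of the field therefore gives $\varphi=\sum_B\varphi^B+\psi$, with independent fields $\varphi^B$. On the cores, $\psi$ has variance at most $C/w$, by \eqref{local}. A union bound shows that $\max|\psi|$ over the cores tends to zero in probability. By Proposition \ref{prop:env},
$$\prod_A\big(1-F_A(v_N+st_N)\big)\longrightarrow e^{-e^{-s}}.$$
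Hence the maximum of $\varphi$ over either family has the announced limit law, uniformly over the translates.

Finally, a given vertex lies in a core for a proportion $1-o(1)$ of the translates. By averaging, there is a translate, depending on $\omega$ and $N$, for which the vertex achieving $M_N$ lies in a core with $P_\omega$-probability $1-o(1)$. On that event, $M_N$ lies between the maxima over the two families.
\end{proof}

\subsection{The cover time}
The environments on the tori may be coupled in any way.

\begin{theorem}\label{thm:cover}
There is a deterministic sequence $u_N\sim(d\log N)^2/(4\kappa)$ such that, almost surely, for all real $s$,
$$\lim_{N\to\infty}P_\omega\Big(\frac{T_N}{2m_N}\le u_N+s\,\frac{d\log N}{2\kappa}\Big)=e^{-e^{-s}}.$$
\end{theorem}

We start with a local model. For $x\in A^\circ$, let $e(x)$ be $\deg(x)$ times the probability that the simple random walk from $x$ leaves $B$ before returning to $A^\circ$. Start the walk according to the measure $e$ and stop it when it leaves $B$. Let $\nu_A$ be the resulting measure of the set of vertices it visits in $A^\circ$. We define $F_A(v)$ as the probability that a Poisson cloud of sets with intensity $v\nu_A$ fails to cover $A^\circ$.

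By the last exit decomposition, the $\nu_A$-mass of the sets meeting $V\subset A^\circ$ is the capacity of $V$ relative to $B^c$. For $x\ne y$, write $\alpha=G_B(x,x)$, $\beta=G_B(y,y)$ and $\gamma=G_B(x,y)$, and suppose $\alpha\ge\beta$. The resistance between $x$ and $y$, when $B^c$ is merged into one vertex, is $r(x,y)=\alpha+\beta-2\gamma$. We have $\operatorname{cap}\{x\}=1/\alpha$ and
\begin{equation}\label{cap}
\operatorname{cap}\{x,y\}=\frac{\alpha+\beta-2\gamma}{\alpha\beta-\gamma^2}
=\frac1\alpha+\frac{(\alpha-\gamma)^2}{\alpha(\alpha\beta-\gamma^2)}\ge\frac1\alpha+\frac{r(x,y)}{4\alpha^2}.
\end{equation}
The inequality uses $\alpha-\gamma\ge r(x,y)/2$ and $\alpha\beta-\gamma^2\le\alpha\,r(x,y)$.

The next lemma expresses that the uncovered part of a trap behaves like a single vertex.

\begin{lemma}\label{lem:hazard}
These functions $F_A$ satisfy {\rm(H1)} and {\rm(H2)}.
\end{lemma}

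\begin{proof}
With $\sigma=\sigma_A$, we have $e^{-v/\sigma}\le F_A(v)\le|A|e^{-v/\sigma}$. Only the second part of (H2) remains, and we may assume $h\ge0$.

Let $U$ be the uncovered set at level $v$, and let $\Delta=\sqrt{\log N}$. If $G_B(x,x)<\sigma-\Delta$, then $x\in U$ with probability at most $e^{-v/\sigma}e^{-v\Delta/\sigma^2}$. If $r(x,y)>\Delta$, then by \eqref{cap} both points are in $U$ with probability at most $e^{-v/\sigma}e^{-v\Delta/(4\sigma^2)}$. Here $v/\sigma^2$ is bounded below and $\log|A|=o(\Delta)$. So, given $U\ne\varnothing$, with probability $1-o(1)$,
$$G_B(x,x)\ge\sigma-\Delta\quad\text{and}\quad r(x,y)\le\Delta\qquad\text{for all }x,y\in U.$$

Fix such a set $U$ and a point $x\in U$, and add an independent cloud of intensity $h\nu_A$. It misses $x$ with probability $e^{-h/\sigma}+o(1)$. It remains to check that a walk from $x$ covers $U$ before leaving $B$, with probability $1-o(1)$.

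In the graph where $B^c$ is merged, an excursion from $x$ visits a given $y\in U$ with probability at least $1/(2d\Delta)$. It visits $B^c$ with probability at most $1/(\sigma-\Delta)$. Take $j=\lceil(\log N)^{7/8}\rceil$ excursions. The probability that one of them visits $B^c$, or that some $y\in U$ is missed by all, is at most
$$\frac j{\sigma-\Delta}+|A|e^{-j/(2d\Delta)}=o(1).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Let $u_N$ be the sequence given by Proposition \ref{prop:env}, and put $v=u_N+st_N$. Place $\lfloor N/w^2\rfloor^d$ cubes of a grid in $\TT_N$, and consider the $N^d$ translates of this family. All estimates below are uniform over the translates.

We work with the lazy walk, which stays put with probability $1/2$. Its stationary law is $\pi(x)=\deg(x)/(2m_N)$. Let $L=\lceil N^{5/2}\rceil$ and $L'=\lceil N^{9/4}\rceil$. Almost surely, Lemma \ref{lem:heat} in the Appendix applies for large $N$. It gives $A^\circ=A\cap\Cc_N$, as well as
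\begin{equation}\label{hit}
P_y(\text{the walk visits $x$ within $L$ steps})\le(\log N)^C|x-y|^{-1/2}.
\end{equation}

\emph{Step 1: one core.}
A \emph{segment} is a stationary lazy walk observed at times $0,\dots,L-1$. Consider a Poisson cloud of independent segments, whose number has mean $4m_Nv/L$. The nonempty traces on $A^\circ$ form a Poisson cloud of intensity $v\nu'_A$. By reversibility at the first entrance in $A^\circ$,
$$\nu'_A(V)=\frac2L\sum_{n=0}^{L-1}\sum_{x\in A^\circ}\deg(x)\,P_x(X_1,\dots,X_n\notin A^\circ)\,P_x\big(\{X_0,\dots,X_{L-1-n}\}\cap A^\circ=V\big).$$
By Lemma \ref{lem:heat} and \eqref{hit}, the walk from $x$ leaves $B$ before time $L'$ and does not come back to $A^\circ$ before time $L$, except with probability $\eta\le|A|(\log N)^C\rho^{-1/2}$. For $L'\le n<L-L'$, we may therefore replace both time horizons by the exit time of $B$, with an error $O(\eta)$. Laziness halves the escape probability, which cancels the factor $2$. Thus, in total variation,
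$$v\|\nu'_A-\nu_A\|\le Cv|A|(\eta+L'/L)=o(1),$$
because $|A|\le w^{2d}$ and $\rho=w^{20d}$.

Each of the two clouds is the union of a cloud of intensity $v\min(\nu_A,\nu'_A)$ and an independent cloud, which is empty with probability $1-o(1)$. Consequently, the segments fail to cover $A^\circ$ with probability $(1+o(1))F_A(v)$.

\emph{Step 2: decorrelation.}
Let $U$ be the set of vertices of the cores which are in $\Cc_N$ and are missed by the cloud. Put $q_x=P_\omega(x\in U)$. By Step 1 and Proposition \ref{prop:env},
\begin{equation}\label{qx}
\sum_xq_x\le N^{o(1)},\qquad\max_xq_x=O(N^{-c_0}).
\end{equation}
Enumerate the cores, and let $Z_i=|U\cap A_i|$ and $I_i=\mathbf 1_{\{Z_i=0\}}$. We use Newman's covariance inequality \cite{New} in the form
\begin{equation}\label{newman}
0\le E_\omega\prod_iI_i-\prod_iE_\omega I_i\le\sum_{i<j}\Cov(I_i,I_j)\le\sum_{i<j}\Cov(Z_i,Z_j).
\end{equation}
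To check it, note that $I_j$, $\sum_{i<j}I_i-\prod_{i<j}I_i$ and $-Z_j-I_j$ are increasing functions of the cloud. Then apply Harris' inequality and an induction on $j$.

We have $\Cov(\mathbf 1_{x\in U},\mathbf 1_{y\in U})=q_xq_y(e^{\mu(x,y)}-1)$, where $\mu(x,y)$ is the mean number of segments visiting both $x$ and $y$. By \eqref{hit},
$$\mu(x,y)\le(\log N)^C|x-y|^{-1/2}.$$
This is less than one for points of distinct cores, since they are at distance at least $w$. By \eqref{qx}, the pairs at distance more than $N^{c_0/(2d)}$ contribute at most $N^{-c_0/(4d)+o(1)}$ to \eqref{newman}. The other pairs contribute at most $N^{-c_0/2+o(1)}$. With Proposition \ref{prop:env}, we conclude that
\begin{equation}\label{cloud}
P_\omega(U=\varnothing)\longrightarrow e^{-e^{-s}}.
\end{equation}

\emph{Step 3: back to the walk.}
The number of segments in the cloud has relative fluctuations $O(N^{-1/5})$. A change of $s$ modifies its mean by a relative amount of order $1/\log N$. By monotonicity, \eqref{cloud} therefore remains true with exactly $j$ independent segments, for any $j=4m_Nv/(L+L')+O(1)$.

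Divide the trajectory of the lazy walk into alternating segments of length $L$ and gaps of length $L'$. By Lemma \ref{lem:heat}, the first $j$ segments are independent up to an error $je^{-N^{1/5}}$ in total variation. Up to the same error, a given gap is independent of the segments which are not adjacent to it.

A gap visits $x$ with probability at most $L'\pi(x)$. The probability that $j-2$ independent segments miss $x$ is at most the value of $q_x$ at the level $v-t_N$. By \eqref{qx} at that level, the probability that some vertex of the cores is visited by one of the first $j$ gaps but by none of the first $j$ segments is at most
$$jL'\,\max_x\pi(x)\,N^{o(1)}+o(1)=o(1).$$
It follows that the lazy walk covers the cores by time $4m_Nv$ with probability tending to $e^{-e^{-s}}$.

A given vertex belongs to a core for a proportion $1-o(1)$ of the translates. So there is a translate for which the last visited vertex of $\Cc_N$ is in a core with $P_\omega$-probability $1-o(1)$. This gives the same limit for the covering of $\Cc_N$.

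Finally, by time $4m_Nv$ the lazy walk has made $2m_Nv+o(m_N)$ moves, with probability tending to one. The theorem follows.
\end{proof}

\section{Appendix}

\subsection{Parallel paths in two shells}
Let $Q$ be a rectangular box and $j\ge1$. A vertex of $S_j(Q)$ is \emph{flat} if exactly one of its coordinates is outside the range of $Q$. Its neighbor in $S_{j+1}(Q)$ is called its continuation.

\begin{lemma}\label{lem:switch}
Color some flat vertices of $S_j(Q)$, using at least two colors. There are two vertices of different colors, a path in $S_j(Q)$ joining them, and a path in $S_{j+1}(Q)$ joining their continuations, such that these paths avoid all other colored vertices and their continuations.
\end{lemma}

\begin{proof}
The shell $S_j$ is connected. A shortest path in it between vertices of different colors has no colored vertex in its interior. We lift this path by the nearest point projection from $S_{j+1}$ to $S_j$.

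For $z\in S_j$, let $I(z)$ be the nonempty set of coordinates which are at distance exactly $j$ from the range of $Q$. The fiber above $z$ is obtained by moving a nonempty subset of these coordinates one step outward. It is therefore connected, and it reduces to the continuation when $z$ is flat.

If $z,z'\in S_j$ are adjacent in the direction $i$, then $I(z)$ and $I(z')$ cannot both contain $i$. So they share an index other than $i$, and the two fibers contain adjacent vertices. The preimage of the path is thus connected, and it contains the required path.
\end{proof}

\subsection{The heat kernel on the torus}

\begin{lemma}\label{lem:heat}
Let $\ell=\lceil\log^2N\rceil$. For large $N$, with probability at least $1-N^{-2}$, the cluster $\Cc_N$ is the set of vertices connected to distance $10\ell$, we have $m_N\ge cN^d/\ell^d$, and the transition probabilities of the lazy walk satisfy
$$p_n(x,y)\le(\log N)^C\big(n^{-d/2}+N^{-d}\big)\quad(n\ge1),\qquad\Big|\frac{p_n(x,y)}{\pi(y)}-1\Big|\le e^{-N^{1/5}}\quad(n\ge N^{9/4}).$$
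\end{lemma}

\begin{proof}
By (P3), we may assume that all vertices are $\ell$-good. The large components around neighboring vertices are then connected to each other. They form a cluster which meets every cube of side $\ell$, and all other clusters have diameter at most $\ell$. This proves the first two assertions.

Divide $\TT_N$ into boxes with sides between $\ell$ and $2\ell$. Let $V\subset\Cc_N$ be nonempty with $\pi(V)\le1/2$. Let $X$ and $X'$ be the sets of boxes meeting $V$ and $\Cc_N\setminus V$. Together they cover the torus, and each has at least $M=c|V|/\ell^d$ elements.

At least $cM^{(d-1)/d}$ boxes of $X$ are equal or adjacent to a box of $X'$. This is clear if $|X\cap X'|\ge M/2$. Otherwise it follows from the isoperimetric inequality of the torus, applied to $X\setminus X'$. Each such box is within distance $10\ell$ of an edge of $\partial V$. Hence $|\partial V|\ge c\ell^{-d}|V|^{(d-1)/d}$.

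Let $\Psi(u)$ be the conductance profile of the lazy walk, that is, the least bottleneck ratio of a set $V$ with $\pi(V)\le\min(u,1/2)$. We have shown that $1/\Psi(u)\le C\ell^dN\min(u,1)^{1/d}$. By Morris and Peres \cite[Theorem 1]{MP}, $|p_n(x,y)/\pi(y)-1|\le\varepsilon$ as soon as
$$n\ge1+\int_{4\min(\pi(x),\pi(y))}^{4/\varepsilon}\frac{4\,du}{u\Psi(u)^2}.$$
The integral is at most $C\ell^{2d}N^2\varepsilon^{-2/d}$ for $\varepsilon\ge1$, and at most $C\ell^{2d}N^2(1+\log(1/\varepsilon))$ for $\varepsilon<1$. These two bounds give the two estimates.
\end{proof}

\end{document}
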